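\documentclass[12pt,reqno]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\let\div\relax\DeclareMathOperator{\div}{div}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\numberwithin{equation}{section}
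\setlist[enumerate]{leftmargin=*}

\title[Non-uniqueness for the primitive equations]{Non-uniqueness of weak solutions of the viscous primitive equations with a subcritical force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lions, Temam, and Wang constructed global weak solutions of the three-dimensional viscous primitive equations for square-integrable data and forces. We show that these solutions need not be unique. For any prescribed $q<\infty$, we find an arbitrarily small datum in $L^2$ and an arbitrarily small force in $L^q_tL^2_x$ which admit two solutions. Without rotation, the force belongs to $L^q_tL^\infty_x$. Both solutions are smooth for positive times and satisfy the energy equality. As in the work of Albritton, Bru\'e, and Colombo on the Navier--Stokes equations, they are separated by an instability which acts at infinitely many scales. Here the instability is stored in the initial datum, which consists of thin jets, and the force is far more integrable than scaling requires.
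\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The primitive equations are the basic model for the large-scale motion of the ocean and the atmosphere. Their mathematical theory began with Lions, Temam, and Wang~\cite{LTW1,LTW2}. At constant temperature and salinity, the equations read
\begin{equation}\label{eq:pe}\tag{PE}
\begin{aligned}
\p_t v+v\cdot\nabla_x v+w\,\p_z v+\omega v^\perp-\Delta v+\nabla_x p&=f,\\
\p_z p=0,\qquad \div_x v+\p_z w&=0 .
\end{aligned}
\end{equation}
Here $v=(v_1,v_2)$ is the horizontal velocity, $w$ is the vertical velocity, $v^\perp=(-v_2,v_1)$, and $\omega\in\R$ is the Coriolis parameter. The symbols $\nabla$ and $\Delta$ without subscript act in all three space variables. We work in the layer $\Omega=\T^2\times(0,2)\ni(x,z)$, with $\T=\R/\Z$, and impose the stress-free conditions
\begin{equation}\label{eq:bc}
\p_z v=0,\qquad w=0\qquad\text{at }z=0,2 .
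\end{equation}
The vertical velocity is thus determined by $v$. We write
\[
w(v)=-\int_0^z\div_x v\,dz',\qquad u(v)=(v,w(v)),\qquad \cB(v,v')=u(v)\cdot\nabla v' ,
\]
and we denote by $H$ the space of $v\in L^2(\Omega;\R^2)$ with $\div_x\int_0^2v\,dz=0$.

\begin{definition}\label{def:weak}
Let $v_0\in H$ and $f\in L^2(\R_+;L^2(\Omega))$. A \emph{weak solution} with datum $v_0$ and force $f$ is a field
\[
v\in C_{\rm w}([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);H^1(\Omega))
\]
such that
\begin{enumerate}
\item for every smooth $\phi$ on $\overline\Omega\times[0,\infty)$ which has compact support and satisfies $\phi(t)\in H$,
\[
\int_0^\infty\!\!\int_\Omega\big[-v\cdot\p_t\phi-v\cdot\cB(v,\phi)+\nabla v:\nabla\phi+(\omega v^\perp-f)\cdot\phi\big]=\int_\Omega v_0\cdot\phi(0);
\]
\item for every $t>0$,
\begin{equation}\label{eq:energy}
\frac12\|v(t)\|_{L^2}^2+\int_0^t\|\nabla v\|_{L^2}^2\,ds\le\frac12\|v_0\|_{L^2}^2+\int_0^t\!\!\int_\Omega f\cdot v .
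\end{equation}
\end{enumerate}
\end{definition}

Weak solutions exist for all such data~\cite{LTW1,LTW2}. In contrast with the Navier--Stokes equations, the primitive equations also have a global regularity theory. Cao and Titi~\cite{CT} proved that data in $H^1$ give rise to unique global strong solutions, see also~\cite{Kob,KZ}. Since a weak solution belongs to $H^1$ at almost every time, the only moment at which uniqueness can be lost is $t=0$.

\emph{Is a weak solution of the primitive equations determined by its datum and its force?} This question goes back to~\cite{LTW1,LTW2} and is discussed, for instance, in~\cite{KPRZ,LT}. Positive answers are known under various additional assumptions, which are recalled in Section~\ref{sec:lit}. We show that in general the answer is no.

\begin{theorem}[Non-uniqueness]\label{thm:main}
Let $\omega\in\R$, $q\in[2,\infty)$, and $\varepsilon>0$. There are $v_0\in H$ and a force $f$ with
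\begin{equation}\label{eq:small}
\|v_0\|_{L^2}+\|f\|_{(L^2\cap L^q)(\R_+;L^2(\Omega))}\le\varepsilon
\end{equation}
for which \eqref{eq:pe}--\eqref{eq:bc} has two distinct weak solutions. Both belong to $C([0,\infty);H)$, are smooth for $t>0$, and satisfy \eqref{eq:energy} with equality. If $\omega=0$, then \eqref{eq:small} holds with $(L^2\cap L^q)(\R_+;L^\infty(\Omega))$ as the space for $f$.
\end{theorem}

The class of the force matters. Without rotation, \eqref{eq:pe} has the Navier--Stokes scaling, for which the space $L^q_tL^p_x$ of forces is critical when $2/q+3/p=3$. A self-similar force has size $t^{-3/2}$ and does not even belong to $L^2_{t,x}$. The forces in Theorem~\ref{thm:main} are subcritical, and they lie in the class $L^2_{t,x}$ which is natural for strong solutions.

\subsection{Strategy}

We start from two ideas of Albritton, Bru\'e, and Colombo~\cite{ABC}. The first, which originates in~\cite{JS,V1,V2}, is that a flow which is unstable on each of infinitely many time scales accumulating at $t=0$ can amplify a perturbation from zero to finite size. The second is that an unstable three-dimensional flow of finite energy can be obtained by using a lower-dimensional unstable flow as the cross-section of a very long object. In~\cite{ABC}, this object is a vortex ring, and it is sustained by a force of critical size.

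A subcritical force cannot sustain such a flow, so our background has to be very close to an unforced solution. Vortices are unsuitable, since a pressure which is independent of $z$ cannot balance the centrifugal force in a thin layer. We use instead straight \emph{jets} $U(x_2,z,t)e_1$, for which \eqref{eq:pe} without rotation reduces to the heat equation. A jet of thickness $r$, speed $A/r$, and length $h$ has energy of order $A^2h$. This can be small while the Reynolds number $A$ is large. Our datum is a sum of jets $b_j$ with rapidly decreasing thicknesses $r_j$, each placed below the preceding one.

The core of each jet is a parabolic shear flow. It is subject to the instability which G\'erard-Varet and Dormy~\cite{GD} established for the Prandtl equations. We capture this instability by an explicit Gaussian solution of the \emph{adjoint} linearized equation. It shows that the $j$th jet amplifies a suitable seed by a factor larger than any power of $1/r_j$, see Section~\ref{sec:jet}.

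This alone does not produce non-uniqueness. A shear flow preserves horizontal frequencies, so the wave amplified by one jet is not a seed for the next. The main task is to \emph{pass the perturbation from one jet to the next with only a polynomial loss}. We do this in Section~\ref{sec:transfer} by adding tiny pulses to the background. A first pulse makes the perturbation generate a vertical velocity, which is felt at once in the whole column above it. A second pulse turns that vertical velocity into a seed. The pulses are chosen by an extremal argument, for which we need neither the shape of the perturbation nor a sharp upper bound on its growth.

The outcome is a non-trivial solution of the linearized equations with zero initial datum. Since the nonlinearity is quadratic, this suffices, by a device which goes back to Golovkin~\cite{Gol}, see also~\cite{DM}. Set
\[
\cE(b)=\p_tb+\cB(b,b)-\Delta b .
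\]

\begin{theorem}[Non-uniqueness, refined]\label{thm:refined}
Let $\omega\in\R$, $q\in[2,\infty)$, and $\varepsilon>0$. There are fields $b$ and $W$ which are smooth on $\overline\Omega\times(0,\infty)$, satisfy \eqref{eq:bc}, and have the following properties.
\begin{enumerate}[label=(\Alph*)]
\item\label{it:A} The field $b$ belongs to $C([0,\infty);H)\cap L^2(\R_+;H^1)$, vanishes for $t\ge1$, and
\[
\|b(0)\|_{L^2}+\|b\|_{L^q_tL^2_x}+\|\cE(b)\|_{L^q_tL^\infty_x}\le\varepsilon .
\]
\item\label{it:B} The field $W$ solves
\begin{equation}\label{eq:lin}
\p_tW+\cB(b,W)+\cB(W,b)+\omega W^\perp-\Delta W=0 ,
\end{equation}
$W(t)\ne0$ for all small $t>0$, and $\|W(t)\|_{H^m}\le C_{m,N}\min(t^N,e^{-t})$ for all $m,N\ge0$.
\end{enumerate}
For each $\sigma>0$, the fields $v^\pm=b\pm\sigma W$ are weak solutions with datum $b(0)$ and force
\begin{equation}\label{eq:force}
f=\cE(b)+\omega b^\perp+\sigma^2\cB(W,W).
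\end{equation}
\end{theorem}

\subsection{Comparison with existing literature}\label{sec:lit}

\emph{Uniqueness for the primitive equations.} Weak solutions are unique when $\p_zv$ also belongs to the energy class~\cite{BGMR,TM}. Kukavica, Pei, Rusin, and Ziane~\cite{KPRZ} proved uniqueness for continuous data. Li and Titi~\cite{LT} treated small $L^\infty$ perturbations of data with $v_0\in L^6$ and $\p_zv_0\in L^2$. Giga, Gries, Hieber, Hussein, and Kashiwabara~\cite{GGHHK} developed a well-posedness theory in the scaling-invariant space $L^\infty_xL^1_z$. The norms of our jets in that space tend to infinity.

\emph{Convex integration.} Chiodaroli and Mich\'alek~\cite{CM} proved non-uniqueness for the inviscid primitive equations. The closest earlier result for the viscous equations is due to Boutros, Markfelder, and Titi~\cite{BMT}, who constructed non-unique generalised weak solutions. Those solutions are not obtained in the energy class. To our knowledge, Theorem~\ref{thm:main} is the first non-uniqueness result in the class of Definition~\ref{def:weak}.

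\emph{Instability and non-uniqueness.} The self-similar scenario for the Navier--Stokes equations was proposed by Jia and \v{S}ver\'ak~\cite{JS}. It was realized with a force in~\cite{ABC}, on the basis of Vishik's unstable vortex~\cite{V1,V2}. Hou, Wang, and Yang~\cite{HWY} gave a computer-assisted construction without a force, see also~\cite{GYSHA}. For unforced versions of Vishik's theorem, see the recent preprints~\cite{Choi,Coi,HQSZ}. These constructions use the full incompressible pressure, and they do not yield solutions of \eqref{eq:pe} in the energy class. Lacunary data and a transfer from high to low frequencies also appear in the work of Coiculescu and Palasek~\cite{CP}, where the transfer is nonlinear and the energy is infinite. Our use of successive pulses is in the spirit of the geometric control theory of Agrachev and Sarychev~\cite{AS}.

\emph{Boundary layer instability.} The growth of short waves at a non-degenerate critical point of a shear flow was found formally by Cowley, Hocking, and Tutty~\cite{CHT} and proved in~\cite{GD}. The relation between parabolic profiles and the harmonic oscillator was studied by De Anna and Kortum~\cite{DK}. Formula \eqref{eq:mode} below is an adjoint form of this instability, with horizontal viscosity and rotation included. We verify it directly.

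\emph{Open problems.} Our force is not zero, and we do not settle the case $f=0$. The force is used to localize the jets, to generate the pulses, and to absorb the last two terms in \eqref{eq:force}. The method also says nothing about the two-dimensional primitive equations, for which the energy is critical.

\section{Linear instability: from a parabolic shear to a jet of finite energy}\label{sec:jet}

\subsection{Preliminaries}\label{sec:prelim}

We remove the pressure by a reflection symmetry. Let $D=\T^2\times(0,1)$. A \emph{background} is a smooth time-dependent field $b$ with compact spatial support in $D$ and
\[
\div_x\int_0^1b\,dz=0 .
\]
We extend it to $\T^2\times(\R/4\Z)$ so that it is even about $z=0$ and $z=1$. A \emph{perturbation} is a smooth real field $W$ on $\T^2\times(\R/4\Z)$ which is even about $z=0$ and odd about $z=1$. Both kinds of field, restricted to $\Omega$, belong to $H$ and satisfy \eqref{eq:bc}.

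The operator $W\mapsto\cB(b,W)+\cB(W,b)+\omega W^\perp$ maps perturbations to perturbations, and it is bounded from $H^m$ to $H^{m-1}$. Hence \eqref{eq:lin} is well posed in the class of perturbations. Until the end of Section~\ref{sec:linearsolution}, $\|\cdot\|$ is the norm of $L^2(D)$, and $\la W,\Psi\ra=\int_DW\cdot\Psi$, without complex conjugation. Since $W=0$ at $z=1$, we have
\begin{equation}\label{eq:L2}
\frac12\frac{d}{dt}\|W\|^2+\|\nabla W\|^2=-\la\cB(W,b),W\ra,\qquad \|u(W)\|\le C\|\nabla W\| .
\end{equation}

A \emph{test field} is a smooth complex field $\Psi$ on $\overline D$ which vanishes near $z=1$ and is independent of $z$ near $z=0$. Define
\begin{equation}\label{eq:K}
\begin{aligned}
\cK_b\Psi&=u(b)\cdot\nabla\Psi-\sum_{i=1}^2\Psi_i\nabla_xb_i-\nabla_x\int_z^1\p_zb\cdot\Psi\,dz',\\
\cL_b\Psi&=\Delta\Psi+\omega\Psi^\perp+\cK_b\Psi .
\end{aligned}
\end{equation}
These operators preserve the class of test fields. Fubini's theorem gives $\int_Dw(W)g=\la W,\nabla_x\int_z^1g\ra$. Consequently, solutions of \eqref{eq:lin} satisfy
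\begin{equation}\label{eq:dual}
\frac{d}{dt}\la W,\Psi\ra=\la W,\p_t\Psi+\cL_b\Psi\ra .
\end{equation}
Note that $\cK_b\Psi=0$ whenever $u(b)$ vanishes near the support of $\Psi$.

We next fix the scales. Let $K\ge20$ be an integer, to be chosen in \eqref{eq:Kchoice}, and let $R_0$ be large. For $j\ge0$, set $R_{j+1}=R_j^K$ and
\begin{equation}\label{eq:scales}
h_j=R_j^{-7},\qquad r_j=R_j^{-K},\qquad \ell_j=\frac{r_j}{R_j},\qquad t_j=h_j^3,\qquad T_j=R_j^{1/2}\ell_j^2 .
\end{equation}
These are, respectively, the length of the $j$th jet, its thickness, its unstable wavelength, its lifetime, and the time during which we use its instability. Observe that
\begin{equation}\label{eq:sep}
h_{j+1}=r_j^7,\qquad t_{j+1}=r_j^{21}<T_j<t_j/4 .
\end{equation}
The jet will be supported in the cube
\[
Q_j=\{|x_1|,|x_2|,|z-z_j|\le2h_j\},\qquad z_j=\tfrac12+10h_j .
\]
These cubes are disjoint, and $Q_{j+1}$ lies below $Q_j$.

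A quantity indexed by $j$ is \emph{negligible} if it is bounded by $C_NR_j^{-N}$ for every $N$. A family of fields indexed by $j$ is \emph{tame} if their $C^m$ norms are bounded by $R_j^{C_m}$ for every $m$. The constants may depend on $K$ and $\omega$, but not on $j$ or $R_0$. Both notions are unchanged if $R_j$ is replaced by $R_{j\pm1}$. All statements below hold when $R_0$ is sufficiently large, depending on $K$ and $\omega$.

Finally, fix an even $\theta\in C_c^\infty(-\frac12,\frac12)$ with $\theta=1$ on $[-\frac14,\frac14]$, and $\zeta\in C_c^\infty(0,1)$ with $\int\zeta=1$.

\subsection{The jet}

\begin{proposition}[Localized jet]\label{pro:jet}
There are an absolute constant $C_0$, independent of $K$, and tame backgrounds $b_j$, defined for $t\ge0$, with the following properties. We omit the index $j$ on $R,h,r,\ell$.
\begin{enumerate}[label=(\roman*)]
\item\label{j:supp} The field $u(b_j)$ is supported in $Q_j\times[0,t_j/2]$.
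\item\label{j:energy} $\|b_j\|_{L^\infty_tL^2}+\|\nabla b_j\|_{L^2_tL^2}\le CR^{-1/2}+R^{C_0}r$.
\item\label{j:force} $\|b_j(t)\|+\|\cE(b_j)(t)\|_{L^\infty}\le R^{C_0}(1+t/r^2)^{-1/2}$.
\item\label{j:sup} $|b_j|+|\nabla b_j|\le R^{C_0}r^{-2}$ and $|\int_0^1b_j\,dz|\le R^{C_0}r$.
\item\label{j:core} In the region $|x_1|\le h/4$, $|x_2|\le r$, $|z-z_j|\le r$, $t\le T_j$, we have $w(b_j)=0$, and $b_j$ differs by a term which is negligible in $C^1$ from
\begin{equation}\label{eq:parabola}
-\ell^{-3}\Big(\frac{(z-z_j)^2}{2}+t\Big)e_1 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Translate $z$ so that $z_j=0$, and put $s=t/r^2$ and $X=(Y,Z)=(x_2,z)/r$. In this proof, the exponents in the factors $R^C$ do not depend on $K$.

\textbf{Step 1. Expansion.} Consider a field $Ue_1$ on $\R^3$, with the vertical velocity computed by integrating from $z=-\infty$. Then
\begin{equation}\label{eq:EU}
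\cE(Ue_1)=\big[r^{-2}(\p_s-\Delta_X)U-\p_1^2U+\cN(U,U)\big]e_1,
\end{equation}
where
\[
\cN(\Phi,\Phi')=\Phi\,\p_1\Phi'-\Big(\int_{-\infty}^Z\p_1\Phi\,dZ'\Big)\p_Z\Phi' .
\]
Let $\cG_m$ be the class of functions $\Phi(s,x_1,X)$, supported in $|x_1|\le h/2$, such that
\[
|\p_1^i\p_X^\alpha\Phi|\le R^{C}(1+s)^{-m-|\alpha|/2}\exp\Big(-\frac{c|X|^2}{1+s}\Big)
\]
for all $i,\alpha$, with $C,c>0$ depending on $i,\alpha$. We use two facts.

First, $\cN$ maps $\cG_m\times\cG_{m'}$ into $\cG_{m+m'}$. Indeed, the integration in $Z$ loses a factor $(1+s)^{1/2}$, and the derivative $\p_Z$ recovers it.

Second, if $F\in\cG_3$, then the solution of $(\p_s-\Delta_X)\Phi=F$ with $\Phi|_{s=0}=0$ belongs to $\cG_1$, and hence $\p_s\Phi\in\cG_2$. To see this, convolve two Gaussians to obtain
\[
|\p_1^i\p_X^\alpha e^{(s-s')\Delta_X}F(s')|\le R^C(1+s')^{-2}(1+s)^{-1-|\alpha|/2}e^{-c|X|^2/(1+s)} ,
\]
and integrate in $s'$. The derivatives $\p_X^\alpha$ are placed on $F$ if $s'\ge s/2$ or $s\le1$, and on the heat kernel otherwise.

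Fix $V_*\in C_c^\infty(\R^2)$ equal to $-Z^6/720$ on $[-2,2]^2$, and let $V=\p_Z^4V_*$. Thus $V=-Z^2/2$ on that square. Because of the four derivatives,
\[
\Phi_0:=R^3\,\theta(x_1/h)\,e^{s\Delta_X}V\in\cG_3,\qquad \int\Phi_0\,dZ=0 .
\]
Define $\Phi_1,\Phi_2\in\cG_1$ as the solutions with zero initial data of
\begin{align*}
(\p_s-\Delta_X)\Phi_1&=-\cN(\Phi_0,\Phi_0),\\
(\p_s-\Delta_X)\Phi_2&=\p_1^2\Phi_0-\cN(\Phi_0,\Phi_1)-\cN(\Phi_1,\Phi_0),
\end{align*}
and set $U=r^{-1}\Phi_0+\Phi_1+r\Phi_2$. All negative powers of $r$ in \eqref{eq:EU} cancel. What remains is
\[
-\p_1^2(\Phi_1+r\Phi_2)+\sum_{i+i'\ge2}r^{i+i'-2}\cN(\Phi_i,\Phi_{i'}),
\]
which is bounded by $R^C(1+s)^{-1}$.

\textbf{Step 2. Truncation.} Let $\widetilde U=\theta(t/t_j)\theta(x_2/h)\theta(z/h)U$. For $t\le t_j=h^3$ and $|(x_2,z)|\ge h/4$, the Gaussian factor is at most $e^{-c/h}$. The spatial cutoffs therefore produce negligible errors. For $t_j/4\le t\le t_j/2$, we have $r^{-1}(1+s)^{-2}\le R^C$, so that $U$ itself obeys the bounds of $\cG_1$. The errors $t_j^{-1}\theta'U$ and $(\theta^2-\theta)\cN(U,U)$ from the time cutoff are thus bounded by $R^C(1+s)^{-1}$. Since
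\begin{equation}\label{eq:rs}
r^2\le2(1+s)^{-1}\qquad\text{for }t\le1,
\end{equation}
we conclude that $|\cE(\widetilde Ue_1)|\le R^C(1+s)^{-1}$.

\textbf{Step 3. Return flow.} It remains to impose the constraint on the vertical integral. Let $\zeta_h(y)=h^{-1}\zeta(y/h-1)$, which is supported in $(h,2h)$, and define
\[
m(x_1,t)=\iint\widetilde U\,dx_2\,dz,\qquad
S(x,t)=\int_{-\infty}^{x_2}\Big(\int\widetilde U\,dz-m\,\zeta_h(x_2')\Big)dx_2' .
\]
The function $S$ vanishes for $|x_2|\ge2h$. Set
\[
b_j=\widetilde Ue_1+b^{\rm ret},\qquad b^{\rm ret}=-\zeta_h(z)\big(m\,\zeta_h(x_2),\ \p_1S\big).
\]
Then $\int b_j\,dz=(\p_2S,-\p_1S)$ is divergence free. Hence $b_j$ is a background, and \ref{j:supp} holds.

Because $\int\Phi_0\,dZ=0$, the contribution of $\Phi_0$ to $m$ and $S$ is negligible. The functions $\Phi_1$ and $\Phi_2$ enter through integrals in $dx_2\,dz=r^2\,dX$. Using $\Phi_1,\Phi_2\in\cG_1$, $\p_s\Phi_1,\p_s\Phi_2\in\cG_2$, and \eqref{eq:rs}, we find
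\begin{gather*}
|b^{\rm ret}|\le R^Cr^2,\qquad |\nabla b^{\rm ret}|+|\nabla_xS|\le R^Cr,\\
|\p_tb^{\rm ret}|+|\Delta b^{\rm ret}|\le R^C(1+s)^{-1}.
\end{gather*}
For $z<h$, we have $u(b_j)=u(\widetilde Ue_1)$, and Step~2 applies. For $z\ge h$, we have $b_j=b^{\rm ret}$ and $|u(b_j)|\le R^Cr$. In both regions, $|\cE(b_j)|\le R^C(1+s)^{-1}$.

\textbf{Step 4. Conclusion.} The energy identity for $e^{s\Delta_X}V$ gives
\[
\sup_t\|r^{-1}\Phi_0\|_{L^2}^2+\int_0^\infty\|\nabla_{x_2,z}(r^{-1}\Phi_0)\|_{L^2}^2\,dt\le CR^6h=CR^{-1}.
\]
By the bounds above, every other contribution to the left-hand side of \ref{j:energy} is at most $R^Cr$. Moreover, $\|b_j(t)\|\le R^C((1+s)^{-5/2}+r)$, which completes \ref{j:force}. Property \ref{j:sup} and tameness follow from the same bounds.

For $|x_1|\le h/4$, the function $\Phi_0$ does not depend on $x_1$, and so $\Phi_1=\Phi_2=0$. In the region described in \ref{j:core}, we therefore have $w(b_j)=0$ and $b_j=R^3r^{-1}(e^{s\Delta_X}V)e_1$, with $X\in[-1,1]^2$ and $s\le R^{-3/2}$. There, $e^{s\Delta_X}V=-(Z^2/2+s)+O(e^{-c/s})$, and likewise for derivatives. This is \ref{j:core}.
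\end{proof}

From now on, we fix an integer
\begin{equation}\label{eq:Kchoice}
K\ge q\,(C_0+20).
\end{equation}
Since $(1+t/r^2)^{-1/2}\le(r^2/t)^{1/(2q)}$, property \ref{j:force} gives
\begin{equation}\label{eq:jetforce}
\|b_j\|_{L^q_tL^2}+\|\cE(b_j)\|_{L^q_tL^\infty}\le CR_j^{C_0}r_j^{1/q}\le R_j^{-1}.
\end{equation}
We write $\bar b=\sum_{j\ge0}b_j$. The sum is finite at each positive time, and $\cE(\bar b)=\sum_j\cE(b_j)$ by \ref{j:supp}.

\subsection{Instability of the jet}

In view of \eqref{eq:dual}, a solution of the adjoint equation which decays in time forces solutions of \eqref{eq:lin} to grow. We now construct one, up to a negligible error.

\begin{proposition}[Adjoint wave packet]\label{pro:packet}
There are $c>0$ and tame test fields $\psi_j(t)$, $0\le t\le T_j$, supported in $\{|x_1|\le h_j/4,\ |x_2|\le r_j/2,\ |z-z_j|\le r_j/2\}$, such that
\begin{equation}\label{eq:packet}
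\|\psi_j(T_j)\|+\sup_{0\le t\le T_j}\|\p_t\psi_j+\cL_{\bar b}\psi_j\|\quad\text{is negligible}
\end{equation}
and
\begin{equation}\label{eq:nondeg}
\Big|\int_0^1\psi_j\cdot e_1\,dz\Big|\ge c\ell_j\qquad\text{for }|x|\le c\ell_j,\quad 0\le t\le c\ell_j^2 .
\end{equation}
\end{proposition}

\begin{proof}
We again omit $j$ and translate $z_j$ to the origin.

\textbf{Step 1. Plane waves.} Let $a=\ell^{-3}$, and consider the shear $-a(z^2/2+t)e_1$ on $\R^3$. With the upper limit in \eqref{eq:K} replaced by $+\infty$, its adjoint equation is
\begin{equation}\label{eq:model}
\p_t\Psi+\Delta\Psi+\omega\Psi^\perp-a\Big(\frac{z^2}2+t\Big)\p_1\Psi+a\nabla_x\int_z^\infty z'\Psi_1\,dz'=0 .
\end{equation}
For $k\in\R^2$ with $k_1>0$, let $\beta$ be the root of $\beta^2=iak_1/2$ with positive real part, so that $\Re\beta=\frac12\sqrt{ak_1}$. We look for a solution
\begin{equation}\label{eq:mode}
\Psi^k=\xi\exp\Big(ik\cdot x-\frac{\beta z^2}{2}+\frac{iak_1t^2}{2}-\lambda t\Big),\qquad \xi\in\mathbb C^2,\quad \xi_1=1 .
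\end{equation}
We have $\Delta\Psi^k=(\beta^2z^2-\beta-|k|^2)\Psi^k$ and
\begin{equation}\label{eq:primitive}
\int_z^\infty z'\Psi_1^k\,dz'=\beta^{-1}\Psi_1^k .
\end{equation}
The terms in \eqref{eq:model} proportional to $z^2$ and to $t$ cancel. Since $ia/\beta=2\beta/k_1$, the equation reduces to
\begin{equation}\label{eq:eigen}
2\beta\,\frac{k}{k_1}\,\xi_1+\omega\xi^\perp=(\lambda+\beta+|k|^2)\,\xi .
\end{equation}

Write $k=\kappa/\ell$, where $|\kappa-(\frac14,0)|\le\frac1{100}$. After multiplication by $\ell^2$, the matrix on the left of \eqref{eq:eigen} is an $O(\ell^2)$ perturbation of a matrix with the two simple eigenvalues $0$ and $2\ell^2\beta=\sqrt{2i\kappa_1}$. The eigenvector of the latter is $\kappa/\kappa_1$. We therefore obtain a solution of \eqref{eq:eigen} with
\[
\lambda=\beta-|k|^2+O(1),\qquad \xi=\kappa/\kappa_1+O(\ell^2),
\]
and $\ell^2\lambda$ and $\xi$ are smooth in $\kappa$, uniformly in $\ell$. In particular,
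\begin{equation}\label{eq:rate}
\ell^2\Re\lambda=\tfrac12\sqrt{\kappa_1}-|\kappa|^2+O(\ell^2)\ge\tfrac18 .
\end{equation}

\textbf{Step 2. Localization.} Let $\rho\ge0$ be smooth and supported in the above disc, with $\int\rho=1$. Then $\Psi=\int\rho(\kappa)\Psi^{\kappa/\ell}\,d\kappa$ solves \eqref{eq:model}. We integrate by parts in $\kappa$ against $e^{i\kappa\cdot x/\ell}$. For $t\le T=R^{1/2}\ell^2$, each $\kappa_2$-derivative of the remaining factors costs $O(R^{1/2})$, and each $\kappa_1$-derivative costs $O(R+z^2/\ell^2)$. Hence, for every $N$,
\begin{equation}\label{eq:decay}
|\Psi|\le C_N\Big(1+\frac{|x_1|}{R\ell}\Big)^{-N}\Big(1+\frac{|x_2|}{R^{1/2}\ell}\Big)^{-N}e^{-cz^2/\ell^2}e^{-t/(8\ell^2)} .
\end{equation}
Up to a power of $R$ independent of $N$, the same estimate holds for each derivative of $\Psi$. By \eqref{eq:primitive}, it also holds for $\int_z^\infty z'\Psi_1\,dz'$ and its derivatives.

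Define
\[
\psi=\theta(2x_1/h)\,\theta(x_2/r)\,\theta(z/r)\,\Psi .
\]
Since $r=R\ell$ and $h\ge R^2\ell$, all the functions just mentioned are negligible, and rapidly decaying, wherever the cutoff differs from $1$. Thus $\psi$ solves \eqref{eq:model} up to a negligible error, also in the column below its support. On the support of $\psi$, the jet $b_j$ agrees with \eqref{eq:parabola} up to a negligible error, by Proposition~\ref{pro:jet}\ref{j:core}, and $\cK_{b_i}\psi=0$ for $i\ne j$. Finally, the last factor in \eqref{eq:decay} equals $e^{-\sqrt R/8}$ at $t=T$. This proves \eqref{eq:packet}.

At $x=0$ and $t=0$, we have $\int\Psi_1\,dz=\int\rho\sqrt{2\pi/\beta}\,d\kappa$. The argument of $\beta$ does not depend on $\kappa$, so the modulus of this integral is comparable to $\ell$. For $t\le\ell^2$, the derivatives of $\int\Psi_1\,dz$ in $x$ and $t$ are $O(1)$ and $O(\ell^{-1})$, respectively. This gives \eqref{eq:nondeg}.
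\end{proof}

\section{Linear instability: from one scale to the next}\label{sec:transfer}

In this section, we fix $j\ge1$, write $R=R_j$, and work on the time interval
\[
I_j=[t_{j+1},t_j].
\]
On $I_j$, only the jets $b_0,\dots,b_j$ are present. We measure the seed which a perturbation provides for the $j$th jet by
\begin{equation}\label{eq:seed}
a_j(W)=|\la W(t_{j+1}),\psi_j(t_{j+1})\ra| .
\end{equation}
Thus $a_j$ is evaluated at the beginning of $I_j$, and $a_{j-1}$ at its end.

\subsection{Pulses}

We use two kinds of spatial profile. Let $J$ be convolution with a standard even mollifier of radius $r_j^4$. A \emph{lower profile} is a field
\[
\gamma=Jg,\qquad\text{where }g\in L^2(Q_j;\R^2),\quad \|g\|\le1,\quad \int g\,dz=0,
\]
and $g$ is extended by zero. An \emph{upper profile} is the real or the imaginary part of one of the fields
\begin{equation}\label{eq:upper}
\Gamma_\tau=-\frac{G(x)}{\int_0^1\psi_{j-1}(x,z',\tau)\cdot e_1\,dz'}\;(z-z_{j-1})\,\theta\Big(\frac{z-z_{j-1}}{2r_{j-1}}\Big)e_1,\qquad \tau\in I_j,
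\end{equation}
where
\[
G(x)=\tfrac12|x|^2\,\theta\Big(\frac{x_1}{20h_j}\Big)\theta\Big(\frac{x_2}{20h_j}\Big).
\]
By \eqref{eq:sep} and \eqref{eq:nondeg}, the denominator in \eqref{eq:upper} has modulus at least $c\ell_{j-1}$ on the support of $G$. All profiles have zero vertical integral, and they form a tame family $\cP_j$.

By tameness, there is an exponent $B\ge3K+1$, independent of $j$ and $R_0$, such that $\|\gamma\|_{C^2}\le R^B$ for all $\gamma\in\cP_j$ and
\begin{equation}\label{eq:products}
\|A_1\cdots A_m\Psi\|\le R^B .
\end{equation}
Here $m\le7$, the field $\Psi$ is a profile or one of the fields $\psi_{j-1}(t)$, and each $A_i$ is of the form $\cL_{\bar b(t)}$ or $\cK_\gamma$, with arbitrary $t\in I_j$ and $\gamma\in\cP_j$.

Divide $I_j$ into cells of a common length $\delta\in[\frac12R^{-3B},R^{-3B}]$. A \emph{control} on $I_j$ is a field $\pi$ which, on each cell $[s,s+\delta]$, is a pulse
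\begin{equation}\label{eq:pulse}
\pi(t)=\delta^2\zeta\Big(\frac{t-s}{\delta}\Big)\gamma,\qquad \gamma\in\cP_j .
\end{equation}
The profile may vary from cell to cell, and it may be zero. Controls are backgrounds, and they form a tame family. They cost very little force. Indeed, $|\p_t\pi|\le C\delta R^B$, and all other terms containing $\pi$ are $O(\delta^2R^{2B})$, so that
\begin{equation}\label{eq:controlforce}
|\pi|+|\nabla\pi|+|\cE(\bar b+\pi)-\cE(\bar b)|\le R^{-1}\qquad\text{on }I_j .
\end{equation}

\subsection{Main result}

\begin{proposition}[Transfer]\label{pro:transfer}
There is a negligible sequence $\eta_j\le1$ with the following property. Suppose that a perturbation $W(t_{j+1})$ satisfies
\begin{equation}\label{eq:hyp}
0<\|W(t_{j+1})\|\le R_{j+1}^{20B}\,a_j(W).
\end{equation}
Then there is a control $\pi$ on $I_j$ such that the solution of \eqref{eq:lin} with $b=\bar b+\pi$ satisfies
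\begin{equation}\label{eq:concl}
\sup_{t\in I_j}\|W(t)\|\le R_j^{20B}\,a_{j-1}(W),\qquad a_j(W)\le\eta_j\,a_{j-1}(W).
\end{equation}
\end{proposition}

The proof rests on two lemmas. The first says that two successive pulses connect any lower profile to the next wave packet.

\begin{lemma}\label{lem:bracket}
For every lower profile $\gamma$ and every $\tau\in I_j$,
\[
\cK_\gamma\cK_{\Gamma_\tau}\psi_{j-1}(\tau)=2\gamma .
\]
\end{lemma}

\begin{proof}
Let $\Psi=\cK_{\Gamma_\tau}\psi_{j-1}(\tau)$. Below the support of $\psi_{j-1}$, only the last term of $\cK$ in \eqref{eq:K} contributes. The cutoff in $z$ in \eqref{eq:upper} equals $1$ on that support. Below it, we therefore have
\[
\Psi=-\nabla_x\int_0^1\p_z\Gamma_\tau\cdot\psi_{j-1}(\tau)\,dz=\nabla_xG .
\]
In particular, $\Psi=x$ on the cube $\{|x_1|,|x_2|,|z-z_j|\le3h_j\}$, whose interior contains the support of $u(\gamma)$. Hence
\[
\cK_\gamma\Psi=\gamma-\sum_ix_i\nabla_x\gamma_i+\nabla_x(\gamma\cdot x)=2\gamma .\qedhere
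\]
\end{proof}

The second lemma says that any substantial growth on $I_j$ is detected by a lower profile.

\begin{lemma}\label{lem:detect}
Let $\pi$ be a control on $I_j$, and let $W$ solve \eqref{eq:lin} with $b=\bar b+\pi$. Let $\mu(t)$ be the supremum of $|\la W(t),\gamma\ra|$ over all lower profiles $\gamma$. Then
\[
\sup_{t\in I_j}\|W(t)\|\le2\|W(t_{j+1})\|+r_j^{-3}\sup_{t_{j+1}\le t\le t_j/2}\mu(t).
\]
\end{lemma}

\begin{proof}
We estimate the right-hand side of the energy identity \eqref{eq:L2}. By Proposition~\ref{pro:jet}\ref{j:sup}, \eqref{eq:Kchoice}, and \eqref{eq:controlforce}, we have $|\nabla(b-b_j)|\le2r_{j-1}^{-3}$ and $|b_j|+|\nabla b_j|\le r_j^{-3}$. Thus
\begin{equation}\label{eq:rest}
|\la\cB(W,b-b_j),W\ra|\le Cr_{j-1}^{-3}\|\nabla W\|\,\|W\| .
\end{equation}

On $Q_j$, write $W=\overline W+\widetilde W$, where $\overline W(x)$ is the average of $W$ over $|z-z_j|\le2h_j$. The field $u(W)$ is divergence free and $\overline W$ is independent of $z$. An integration by parts therefore gives
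\[
\la\cB(W,b_j),W\ra=\int_{Q_j}\Big[\cB(W,b_j)\cdot\widetilde W-(\widetilde W\cdot\nabla_x\overline W)\cdot b_j-(\overline W\cdot\nabla_x\overline W)\cdot b_j\Big].
\]
In the last term, $b_j$ enters only through its vertical integral. That term is thus bounded by $R^{C_0}r_jh_j^{-1}\|W\|\|\nabla W\|\le\|W\|\|\nabla W\|$. Hence
\begin{equation}\label{eq:own}
|\la\cB(W,b_j),W\ra|\le C\|\nabla W\|\big(r_j^{-3}\|\widetilde W\|_{L^2(Q_j)}+\|W\|\big),
\end{equation}
and the left-hand side vanishes for $t\ge t_j/2$.

The norm $\|\widetilde W\|_{L^2(Q_j)}$ is the supremum of $\la W,g\ra$ over the fields $g$ in the definition of a lower profile. Since $\la W,g\ra=\la W,Jg\ra+\la W-JW,g\ra$, we get
\[
\|\widetilde W\|_{L^2(Q_j)}\le\mu(t)+Cr_j^4\|\nabla W\| .
\]
Insert this in \eqref{eq:own}. Together with \eqref{eq:L2}, \eqref{eq:rest}, and Young's inequality, it yields
\[
\frac{d}{dt}\|W\|^2\le Cr_{j-1}^{-6}\|W\|^2+Cr_j^{-6}\mu(t)^2\,\mathbf 1_{\{t\le t_j/2\}} .
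\]
As $|I_j|\le r_{j-1}^{21}$, the claim follows from Gr\"onwall's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:transfer}]
For a control $\pi$, let $W^\pi$ be the solution with background $\bar b+\pi$ and the given value at $t_{j+1}$. Define
\[
M=\sup_\pi\ \sup_{t\in I_j}\|W^\pi(t)\| ,
\]
where the first supremum runs over all controls. By \eqref{eq:L2} and \eqref{eq:controlforce}, $M$ is finite.

\textbf{1. The jet amplifies the seed.} Take $\pi=0$, and integrate \eqref{eq:dual} with $\Psi=\psi_j$ over $[t_{j+1},T_j]\subset I_j$. By \eqref{eq:packet},
\begin{equation}\label{eq:gain}
a_j(W)\le\eta_j'M,
\end{equation}
where $\eta_j'$ is negligible and independent of $W$. In particular, \eqref{eq:hyp} implies that $\|W(t_{j+1})\|\le M/8$.

\textbf{2. Choice of a time.} Choose a control $\pi^*$ such that $W^*=W^{\pi^*}$ satisfies $\sup_{I_j}\|W^*\|\ge M/2$. Recall that $r_j^{3}=R^{-3K}\ge R^{1-B}$. By Lemma~\ref{lem:detect}, there are a time $t\le t_j/2$ in $I_j$ and a lower profile $\gamma$ with $|\la W^*(t),\gamma\ra|\ge R^{-B}M$. Let $s$ be the left endpoint of a cell containing $t$. By \eqref{eq:dual} and \eqref{eq:products}, the pairing changes by at most $C\delta R^BM$ between $s$ and $t$. Hence
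\[
|\la W^*(s),\gamma\ra|\ge\tfrac12R^{-B}M .
\]
Put $\tau=s+2\delta\in I_j$ and $\Psi=\psi_{j-1}(\tau)$. By Lemma~\ref{lem:bracket}, one of the two upper profiles $\gamma'\in\{\Re\Gamma_\tau,\Im\Gamma_\tau\}$ satisfies
\begin{equation}\label{eq:main}
|\la W^*(s),\cK_\gamma\cK_{\gamma'}\Psi\ra|\ge\tfrac12R^{-B}M .
\end{equation}

\textbf{3. Two pulses.} For $\nu=(\nu_1,\nu_2)\in\{0,1\}^2$, define a control $\pi^\nu$ as follows. It equals $\pi^*$ before time $s$, has profile $\nu_1\gamma$ on $[s,s+\delta]$, has profile $\nu_2\gamma'$ on $[s+\delta,\tau]$, and vanishes after time $\tau$. The four solutions $W^\nu=W^{\pi^\nu}$ equal $W^*(s)$ at time $s$. By the definition of $M$, they are all bounded by $M$ on $I_j$.

On $[s,\tau]$, the corresponding adjoint operator is
\[
\cL^\nu(t)=\cL_{\bar b(t)}+\nu_1\delta^2\zeta\Big(\frac{t-s}\delta\Big)\cK_\gamma+\nu_2\delta^2\zeta\Big(\frac{t-s-\delta}\delta\Big)\cK_{\gamma'} .
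\]
Let $F(\nu)=\la W^\nu(\tau),\Psi\ra$. We iterate the integral form of \eqref{eq:dual} seven times and use \eqref{eq:products} for the remainder. This gives
\begin{multline*}
F(\nu)=\sum_{m=0}^6\ \int_{s<s_m<\dots<s_1<\tau}\la W^*(s),\cL^\nu(s_m)\cdots\cL^\nu(s_1)\Psi\ra\,ds_1\cdots ds_m\\
+O(\delta^7R^BM).
\end{multline*}
Expand the products, and form the mixed difference in $\nu$. Only the terms which contain both pulses survive. There are none for $m\le1$. For $m=2$, there is exactly one, with $s_2$ in the first cell and $s_1$ in the second. For $3\le m\le6$, the surviving terms are $O(\delta^{4+m}R^BM)$. Therefore
\begin{multline*}
F(1,1)-F(1,0)-F(0,1)+F(0,0)\\
=\delta^6\la W^*(s),\cK_\gamma\cK_{\gamma'}\Psi\ra+O(\delta^7R^BM).
\end{multline*}
By \eqref{eq:main} and $\delta\le R^{-3B}$, the right-hand side has modulus at least $\frac14\delta^6R^{-B}M$. Consequently, some $\nu$ satisfies
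\[
|F(\nu)|\ge\tfrac1{16}\delta^6R^{-B}M\ge2^{-10}R^{-19B}M .
\]

\textbf{4. Conclusion.} Take $\pi=\pi^\nu$ and $W=W^\nu$. On $[\tau,t_j]$ the background is $\bar b$, and $t_j\le T_{j-1}$. By \eqref{eq:dual} and \eqref{eq:packet}, the pairing $\la W,\psi_{j-1}\ra$ changes on this interval by a negligible multiple of $M$. Thus
\[
a_{j-1}(W)\ge R^{-20B}M .
\]
Since $\sup_{I_j}\|W\|\le M$, this proves the first inequality in \eqref{eq:concl}. The second follows from \eqref{eq:gain}, with $\eta_j=R_j^{20B}\eta_j'$.
\end{proof}

\section{Non-uniqueness}\label{sec:nonuniqueness}

\subsection{The linear solution}\label{sec:linearsolution}

We now iterate Proposition~\ref{pro:transfer}, starting from smaller and smaller scales.

\begin{proposition}\label{pro:linear}
There is a background $\pi$, defined for $t>0$, which vanishes for $t\ge t_1$ and satisfies \eqref{eq:controlforce} on every $I_j$, $j\ge1$, such that \eqref{eq:lin} with $b=\bar b+\pi$ has a solution $W$ with the properties in Theorem~\ref{thm:refined}\ref{it:B}.
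\end{proposition}

\begin{proof}
In this proof $R_0$ is fixed, and constants may depend on it.

\textbf{Step 1. Finite chains.} Let $n\ge1$. By \eqref{eq:nondeg}, $\|\psi_n(t_{n+1})\|\ge c^2\ell_n^2$. Let $W^n(t_{n+1})$ be the real or the imaginary part of $\psi_n(t_{n+1})$, whichever has the larger norm, extended by reflection to a perturbation. Then
\[
\|W^n(t_{n+1})\|\ge r_n^3=R_{n+1}^{-3},\qquad a_n(W^n)\ge\|W^n(t_{n+1})\|^2 .
\]
Hence \eqref{eq:hyp} holds for $j=n$. The conclusion \eqref{eq:concl} at index $j$ implies the hypothesis \eqref{eq:hyp} at index $j-1$. We may therefore apply Proposition~\ref{pro:transfer} for $j=n,n-1,\dots,1$. Controls vanish near the endpoints of their intervals, so they combine to a smooth background $\pi^n$ on $[t_{n+1},t_1]$. We extend it by zero to later times, and we obtain a solution $W^n$ on $[t_{n+1},\infty)$.

Multiply $W^n$ by a constant so that
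\begin{equation}\label{eq:normalize}
a_0(W^n)=1 .
\end{equation}
The second inequality in \eqref{eq:concl} then gives $a_j(W^n)\le\eta_j$ for $1\le j\le n$. By the first inequality, and since $R_j=R_{j-1}^K$,
\begin{equation}\label{eq:flatL2}
\sup_{t\in I_j}\|W^n(t)\|\le C_NR_j^{-N}\qquad\text{for all }N\text{ and }1\le j\le n,
\end{equation}
with $C_N$ independent of $j$ and $n$.

\textbf{Step 2. Higher derivatives.} The background is tame on $I_j$. The $H^m$ energy estimate on $\T^2\times(\R/4\Z)$, followed by interpolation, gives
\begin{align*}
\frac{d}{dt}\|W^n\|_{H^m}^2+\|W^n\|_{H^{m+1}}^2&\le R_j^{C_m}\|W^n\|_{H^m}^2\\
&\le\|W^n\|_{H^{m+1}}^2+R_j^{C_m'}\|W^n\|^2
\end{align*}
on $I_j$. Also, $\|W^n(t_{n+1})\|_{H^m}\le R_n^{C_m}\|W^n(t_{n+1})\|$, by the tameness of $\psi_n$ and the lower bound in Step~1. We integrate, use \eqref{eq:flatL2}, and sum over the intervals $I_n,\dots,I_j$. It follows that \eqref{eq:flatL2} holds in every $H^m$. For $t\in I_j$, we have $t\ge R_j^{-21K}$. Hence
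\begin{equation}\label{eq:flat}
\|W^n(t)\|_{H^m}\le C_{m,N}\,t^N\qquad\text{for }t_{n+1}\le t\le t_1 .
\end{equation}
For $t\ge t_1$, the background is $b_0$, which vanishes after time $t_0$. The lowest eigenvalue of $-\Delta$ on perturbations is $\pi^2/4>1$, so that $\|W^n(t)\|_{H^m}\le C_me^{-t}$.

\textbf{Step 3. The limit.} On compact subintervals of $(0,\infty)$, the fields $\pi^n$ and $W^n$ are bounded in every $C^m$, uniformly in $n$. Along a subsequence, they converge there with all derivatives to fields $\pi$ and $W$. The equation \eqref{eq:lin}, the bound \eqref{eq:controlforce}, and the estimates of Step~2 pass to the limit. By \eqref{eq:normalize}, $W(t_1)\ne0$. Since \eqref{eq:lin} has forward uniqueness from any positive time, $W(t)\neq0$ for all $t\in(0,t_1]$.
\end{proof}

\subsection{Nonlinear construction}

\begin{proof}[Proof of Theorems~\ref{thm:refined} and~\ref{thm:main}]
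Let $b=\bar b+\pi$ and $W$ be given by Proposition~\ref{pro:linear}, and restrict them to $\Omega$. Property \ref{it:B} has been proved.

By Proposition~\ref{pro:jet}\ref{j:energy} and \eqref{eq:Kchoice}, the series $\sum_jb_j$ converges in $C([0,\infty);H)\cap L^2(\R_+;H^1)$, with norm at most $CR_0^{-1/2}$. By \eqref{eq:controlforce}, $\pi(t)\to0$ in $C^1$ as $t\to0$. The estimates \eqref{eq:jetforce} and \eqref{eq:controlforce} give
\[
\|b\|_{L^q_tL^2_x}+\|\cE(b)\|_{L^q_tL^\infty_x}\le C\sum_{j\ge0}R_j^{-1}\le CR_0^{-1}.
\]
These constants do not depend on $R_0$. Thus \ref{it:A} holds if $R_0$ is large.

Let $v^\pm=b\pm\sigma W$. Since $\cB$ is bilinear and $W$ solves \eqref{eq:lin},
\[
\p_tv^\pm+\cB(v^\pm,v^\pm)+\omega(v^\pm)^\perp-\Delta v^\pm=\cE(b)+\omega b^\perp+\sigma^2\cB(W,W).
\]
Hence $v^+$ and $v^-$ are classical solutions of \eqref{eq:pe}--\eqref{eq:bc} for $t>0$, with $p=0$ and the same force \eqref{eq:force}. They belong to $C([0,\infty);H)\cap L^2(\R_+;H^1)$, and both converge to $b(0)$ in $L^2$ as $t\to0$. The weak formulation and the energy equality hold from any positive initial time. We let this time tend to zero, which is justified because $v^\pm$, $w(v^\pm)$, $\nabla v^\pm$, and $f$ are square integrable in space-time. Thus $v^\pm$ are weak solutions, and they satisfy \eqref{eq:energy} with equality. They differ at all small positive times. This proves Theorem~\ref{thm:refined}.

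Finally, \ref{it:B} gives $\|\cB(W,W)(t)\|_{L^\infty}\le Ce^{-2t}$, and the other terms in \eqref{eq:force} vanish for $t\ge1$. We obtain \eqref{eq:small} by applying Theorem~\ref{thm:refined} with a smaller $\varepsilon$ and then choosing $\sigma$ small. If $\omega=0$, every term in \eqref{eq:force} has been estimated in $L^\infty(\Omega)$. This proves Theorem~\ref{thm:main}.
\end{proof}

\end{document}
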